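\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\begin{document}

\title{Euler hits circuits: Hitting-sets, lower bounds for depth-$6$ circuits of bounded transcendence degree over every field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Agrawal, Saha, Saptharishi and Saxena used the Jacobian to hit circuits $C(T_1,\ldots,T_m)$, where the $T_i$'s are products of linear polynomials and have constant transcendence degree. Their result needs zero or large characteristic. We show that this model can be \emph{nested}, and that no assumption on the field is needed. We give polynomial time hitting-sets for $C(T_1,\ldots,T_m)$ when every factor of every $T_i$ is itself a circuit of this kind, with leaves of any constant degree. Neither the fanins nor the degrees of these factors need be constant. Special cases include, over every field:
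\begin{itemize}
\item depth-$6$ circuits $\Sigma^{r}\Pi\Sigma^{k}\Pi\Sigma\Pi^{\delta}$ with $r,k,\delta$ constant, and
\item depth-$5$ circuits $\Sigma^{r}\Pi\Sigma^{k}\Pi\Sigma$ of degree $d$, in time $\mathrm{poly}(n)\cdot d^{O(rk)}$.
\end{itemize}
The tool is a numerical criterion. A linear map that preserves certain \emph{Euler characteristics} of the leaves is faithful to everything computed in two layers above them. The criterion also gives a lower bound for the determinant that holds for circuits of any size.
\end{abstract}

\section{Introduction}

A small arithmetic circuit can describe a polynomial with exponentially many monomials, so it is not easy to decide whether that polynomial is zero. This is the problem of \emph{polynomial identity testing} (PIT). One evaluation at a random point solves it with high probability. A blackbox derandomization replaces the random point by a \emph{hitting-set}, which is an explicit set containing a non-root of every nonzero polynomial in the class. Derandomizing PIT implies circuit lower bounds \cite{KI04}, and polynomial size hitting-sets for depth $4$ would give quasi-polynomial ones for all circuits of polynomial degree \cite{AV08}.

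Much of the progress has come from bounding some parameter of a shallow circuit. Write $\Sigma^k$ and $\Pi^\delta$ for layers of fanin at most $k$ and $\delta$. The literature gives polynomial time hitting-sets for the following models, with $k,\delta$ constant:
\begin{itemize}
\item $\Sigma^k\Pi\Sigma$ over every field \cite{SS12};
\item $C(T_1,\ldots,T_m)$, for products of linear polynomials $T_i$ of transcendence degree $k$, in zero or large characteristic \cite{ASSS};
\item $\Sigma^2\Pi\Sigma\Pi^\delta$ over every field \cite{BMS13};
\item $\Sigma^3\Pi\Sigma\Pi^\delta$ in characteristic zero \cite{PS21,GOS25}, and over every field if one summand is squarefree \cite{GW25};
\item $\Sigma^k\Pi\Sigma\Pi^2$ in characteristic zero \cite{GOSSS26}.
\end{itemize}
In zero or large characteristic there are also a quasi-polynomial test for $\Sigma^k\Pi\Sigma\Pi^\delta$ \cite{DDS21} and a subexponential test for every constant depth \cite{LST21}.

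Two restrictions stand out. First, every model in the list has just one layer of unbounded products, whose factors have constant degree. Second, the Jacobian is a general tool only in zero or large characteristic. Substitutes for small characteristic exist \cite{MSS14,PSS18}, but the cost of the resulting faithful maps grows with the inseparable degree \cite{CS19}.

\medskip
\noindent\textbf{\large Our contribution - }We remove both restrictions at once. We allow a second layer of unbounded products, so that the factors are themselves large circuits of unbounded degree, and we work over an arbitrary field. In both layers the top gate may be any polynomial of any number of products, provided that these products have bounded transcendence degree. The hitting-sets are elementary. Their analysis uses classical theorems on $\ell$-adic cohomology.

\subsection{Two hitting-sets (\& a lower bound)}

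The \emph{transcendence degree} of a set of polynomials, written $\trdeg$, is the size of a largest algebraically independent subset.

\begin{definition}
An \emph{$(r,k,\delta)$-circuit} over $\F$ consists of the following.
\begin{itemize}
\item A finite set $\cP\subset\F[x_1,\ldots,x_n]$ of \emph{leaves}, each of degree at most $\delta$.
\item \emph{Inner gates} $f_j=C_j(S_{j,1},\ldots,S_{j,m_j})$ for $j\in[s]$. Each $S_{j,i}$ is a product of leaves, and $\trdeg\{S_{j,1},\ldots,S_{j,m_j}\}\le k$ for each $j$.
\item The \emph{output} $F=C(T_1,\ldots,T_m)$. Each $T_i$ is a product of inner gates, and $\trdeg\{T_1,\ldots,T_m\}\le r$.
\end{itemize}
Here $r,k,\delta\ge1$, products may repeat factors, and $C,C_1,\ldots,C_s$ are arbitrary polynomials.
\end{definition}

The bound $k$ applies to each inner gate separately. The leaves together, and the inner gates together, may have transcendence degree $n$.

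\begin{theorem}\label{thm:main}
Fix $r,k,\delta$. Over any field, a hitting-set for the $n$-variate polynomials of degree at most $d$ computed by $(r,k,\delta)$-circuits can be constructed in time $n^{O_{r,k,\delta}(1)}\cdot(d+1)^{O(rk)}$.
\end{theorem}

As usual, the points lie in an extension field when $\F$ is small. The size of the circuit plays no role. If $C$ and the $C_j$'s are sums, we get the depth-$6$ circuits $\Sigma^r\Pi\Sigma^k\Pi\Sigma\Pi^\delta$. Every model in the list above is a special case.

For linear leaves all exponents are explicit. The Vandermonde map that hits depth $3$ \cite{SS12} turns out to hit depth $5$ as well.

\begin{theorem}\label{thm:linear}
Over any field, the map $x_i\mapsto\sum_{j=1}^{4rk+2k+1}t^{ij}y_j$ keeps every nonzero $(r,k,1)$-circuit nonzero. Hence a hitting-set for such circuits of degree at most $d$ can be constructed in time $\mathrm{poly}(n)\cdot(d+1)^{O(rk)}$.
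\end{theorem}

This stays quasi-polynomial when $r$ and $k$ are polylogarithmic. A monomial is a product of linear polynomials, so the theorem also covers $\Sigma^r\Pi\Sigma^k\Pi$ circuits with unbounded bottom fanin.

The first open problem of \cite{ASSS} is PIT for depth-$4$ circuits of constant top fanin. Theorem~\ref{thm:main} solves it, over every field, whenever each factor has bounded degree \emph{or} bounded sparsity. We do not solve it for arbitrary sparse factors.

Our last result extends the $\Omega(n)$ transcendence degree lower bound of \cite{ASSS} for the determinant to two layers and to every field.

\begin{theorem}\label{thm:lower}
Over any field, if an $(r,k,1)$-circuit of any size computes the $n\times n$ determinant, then $4rk+2k+1\ge n$.
\end{theorem}

\subsection{Our ideas}

Following \cite{BMS13,ASSS}, we look for an affine map $\lambda:\A^c\to\A^n$, with $c$ constant, that preserves $\trdeg\{T_i\}$. In \cite{ASSS} the Jacobian has a certificate made of a few factors, and $\lambda$ is chosen to preserve the way their zero sets meet. For inner gates this is too much to ask. If $\zeta$ is a primitive $e$-th root of unity and the $q_i$'s have low degree, then
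\[
\prod_i\prod_{a=1}^{e}(1-\zeta^a x_0q_i)-1\;=\;-x_0^e\Big(\sum_iq_i^e+x_0^e(\cdots)\Big)
\]
is an inner gate. The two factors on the right meet along an arbitrary sum of powers, which our map may well send to zero. So we need an argument that never asks how the zero sets meet.

It is easiest to describe the argument by viewing $\lambda$ as a pseudorandom generator over a large finite field.
\begin{enumerate}
\item Let $U$ be the set where no leaf vanishes. By inclusion-exclusion, preserving the Euler characteristics of the linear sections of $U$ amounts to hitting polynomials of constant degree.
\item Such a $\lambda$ fools every multiplicative character of every product of leaves. The reason is that twisting by a character does not change an Euler characteristic.
\item By Fourier inversion, $\lambda$ then fools any function of a few such products, and so any few inner gates.
\item Hence it fools the event ``all these gates vanish'', for any number of gates. By inclusion-exclusion again, it fools the event ``no gate vanishes''.
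\item The algebraic independence of the $T_i$'s can be read off from the set where no gate vanishes.
\end{enumerate}
Counting points is too coarse for the last step. We therefore carry out all the steps on the cohomology groups that govern the counts. The Jacobian is replaced by a cup product, which detects algebraic independence in every characteristic. In step 4, errors of high cohomological degree could descend to low degree through the many terms of the inclusion-exclusion. However, they keep their Frobenius \emph{weight} as they descend, and this separates them from the cup product.

Several ingredients have precedents. Step 2 is in the spirit of Teissier's criterion for equisingularity by plane sections \cite{Tei73}, and uses a semicontinuity argument as in Katz \cite{Kat03}. Step 3 is an elementary case of the Mellin transform of Gabber and Loeser \cite{GL96}, and plays the role that the XOR lemma plays for small-bias spaces \cite{NN93}. Bogdanov \cite{Bog05} obtained generators for low-degree polynomials by derandomizing Bertini's theorem, which is the first case of the Lefschetz theorem that we derandomize.

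\section{Preliminaries: Cohomology and faithful maps}

The geometric arguments take place over $\overline{\F}_p$; other fields are handled by specialization in Lemma~\ref{lem:transfer}. Fix a prime $\ell\ne p$ and put $\Lambda=\overline{\mathbb Q}_\ell$. Cohomology is \'etale, with coefficients in $\Lambda$ unless stated otherwise. All sheaves are constructible, all complexes are bounded, and everything is defined over some finite field $\F_q$. We write $\Gm=\A^1\setminus\{0\}$. \emph{General} means ``in a dense open set''. A \emph{Kummer sheaf} is a rank one local system of finite order prime to $p$.

We use the standard formalism of base change, the projection formula and trace maps \cite{Del77,Mil80}. Beyond that we need four facts. A geometric Frobenius eigenvalue of absolute value $q^{w/2}$ has \emph{weight} $w$, and the Tate twist $(1)$ lowers weights by $2$.

\begin{fact}[Weights, duality, Artin vanishing \cite{Del80,Mil80}]\label{fact:basic}
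Let $Y$ be a variety of dimension $e$.
\begin{enumerate}
\item[(a)] $H^i_c(Y,\cF)=0$ for every sheaf $\cF$ and $i>2e$. The weights of $H^i_c(Y)$ are at most $i$.
\item[(b)] If $Y$ is smooth and irreducible and $\cL$ is a local system, then $H^i(Y,\cL)$ is dual to $H_c^{2e-i}(Y,\cL^\vee)(e)$.
\item[(c)] If $Y$ is affine, then $H^i(Y,\cF)=0$ for $i>e$. If it is also as in (b), then $H^i_c(Y,\cL)=0$ for $i<e$.
\end{enumerate}
\end{fact}

For $Y\subseteq\A^n$ and an affine map $\lambda:\A^e\to\A^n$, put $Y_\lambda=\lambda^{-1}(Y)$. Pullbacks of sheaves keep their names. Call a map on cohomology \emph{$e$-connected} if it is bijective in degrees less than $e$ and injective in degree $e$.

\begin{fact}[Generic Lefschetz theorem]\label{fact:lef}
Let $V\subseteq\A^n$ be affine and open, let $\cL$ be a local system on $V$, and let $e\le n$. For a general affine map $\mu:\A^e\to\A^n$, the restriction $H^*(V,\cL)\to H^*(V_\mu,\cL)$ is $e$-connected.
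\end{fact}

This is Deligne's theorem on general hyperplane sections \cite[\S3.4]{Kat93}, applied $n-e$ times. Next, put $\chi(Y)=\sum_i(-1)^i\dim H^i_c(Y)$.

\begin{fact}[Euler characteristic \cite{Del77,Ill81}]\label{fact:euler}
\leavevmode
\begin{enumerate}
\item[(a)] $\chi$ is independent of $\ell$ and additive over partitions into locally closed sets.
\item[(b)] For a separated morphism of schemes of finite type over $\mathbb Z$, the Euler characteristic of the geometric fibres is a constructible function on the base.
\item[(c)] If $V$ is smooth and irreducible and $\cL$ is a Kummer sheaf, then $\sum_i(-1)^i\dim H^i(V,\cL)=\chi(V)$.
\end{enumerate}
\end{fact}

\begin{fact}[Sheaves on $\Gm$; see \cite{Kat88}]\label{fact:gm}
Let $\cF$ be a nonzero sheaf on $\Gm$ with $H^0_c(\Gm,\cF)=0$ and with Euler characteristic zero. Then $\cF$ is a local system and has a Kummer quotient.
\end{fact}

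Indeed, the Grothendieck--Ogg--Shafarevich formula forces $\cF$ to be lisse and tame. The tame fundamental group of $\Gm$ is procyclic. Since $\cF$ is defined over a finite field, Grothendieck's monodromy theorem says that the eigenvalues of a generator are roots of unity.

We now define our substitute for the Jacobian. The space $H^\rho(\Gm^\rho)$ is one-dimensional, of weight $2\rho$. Fix a generator $\theta_\rho$. If polynomials $T_1,\ldots,T_\rho$ have no zeros on a nonempty open set $V\subseteq\A^n$, their \emph{symbol} is
\[
\{T_1,\ldots,T_\rho\}:=(T_1,\ldots,T_\rho)^*\theta_\rho\in H^\rho(V).
\]
It is the analogue of $\frac{dT_1}{T_1}\wedge\cdots\wedge\frac{dT_\rho}{T_\rho}$. Replacing $T_1$ by $T_1^p$ kills this form, but it only multiplies the symbol by $p$.

\begin{lemma}[Symbol criterion]\label{lem:symbol}
$T_1,\ldots,T_\rho$ are algebraically independent if and only if their symbol is nonzero.
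\end{lemma}
\noindent\emph{Proof: Artin vanishing and residues, see Appendix~\ref{app:prel}.}

\begin{lemma}[Faithful maps \cite{BMS13,ASSS}]\label{lem:faithful}
If $\trdeg\{T_i\circ\lambda\}_i=\trdeg\{T_i\}_i$ and $F=C(T_1,\ldots,T_m)$ is nonzero, then $F\circ\lambda\neq0$.
\end{lemma}

This holds because a surjection between finitely generated domains of equal dimension over a field is injective.

\section{Preserving the leaves}\label{sec:leaves}

Let $\cP$ be a finite set of nonzero leaves, and let $U\subseteq\A^n$ be the affine open set where none of them vanishes. We consider affine maps $\lambda:\A^c\to\A^n$. By adding unused variables we may assume $c\le n$.

Let $B_e$ be the affine space of all affine maps $\A^e\to\A^n$. By Fact~\ref{fact:euler}(b), there is a largest dense open set $\Omega_e\subseteq B_e$ on which $\nu\mapsto\chi(U_\nu)$ is constant.

\begin{definition}
A map $\lambda\in B_c$ is \emph{regular} if for every $0\le e\le c$ there is an affine map $\mu:\A^e\to\A^c$ with $\lambda\mu\in\Omega_e$.
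\end{definition}

Each condition is open in $\mu$, so it then holds for general $\mu$. This has two consequences for a regular $\lambda$. First, $\chi(U_\lambda)$ takes the general value, since for $e=c$ we may choose $\mu$ invertible. Second, $\lambda\mu$ is regular for general $\mu:\A^{c-1}\to\A^c$, since the restrictions of a general $\mu$ to the coordinate subspaces $\A^e$ are general.

\medskip
\noindent\textbf{Certificate of regularity:} Fix $e$ and $\delta$, and put $N=\binom{e+\delta}{\delta}$. An $N$-tuple of $e$-variate polynomials of degree at most $\delta$ has an $N\times N$ coefficient matrix. By Fact~\ref{fact:euler}(b), there is a finite set $\Theta_{e,\delta}$ of integer polynomials in its entries with the following property. In each characteristic, the Euler characteristic of the common zero set of the tuple is determined by which members of $\Theta_{e,\delta}$ vanish. We add all minors of the matrix to $\Theta_{e,\delta}$. For $\delta=1$ the zero set is empty or an affine space, so we let $\Theta_{e,1}$ consist of the minors alone. These sets do not depend on $n$, on $\cP$, or on the field.

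For $\theta\in\Theta_{e,\delta}$ and leaves $g_1,\ldots,g_N$, with repetitions allowed, the function
\[
\nu\;\longmapsto\;\theta(g_1\circ\nu,\ldots,g_N\circ\nu)
\]
is a polynomial on $B_e$. We call it a \emph{test}. The tests with $e\le c$ have degree at most a constant $E=E(c,\delta)$. The next definition makes sense over any field.

\begin{definition}
A map $\lambda\in B_c$ \emph{passes the tests} if, for every $e\le c$, every test on $B_e$ that is not identically zero is nonzero at the restriction of $\lambda$ to the first $e$ coordinates.
\end{definition}

\begin{lemma}[Certificate]\label{lem:tests}
A map that passes the tests is regular.
\end{lemma}
\noindent\emph{Proof: Inclusion-exclusion, see Appendix~\ref{app:tests}.}

\medskip
In Fact~\ref{fact:lef} the meaning of ``general'' depends on the local system and is not explicit. The next lemma shows that a regular map is general enough for all Kummer sheaves at once.

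\begin{lemma}[Euler implies Lefschetz]\label{lem:lef}
If $\lambda\in B_c$ is regular and $\cL$ is a Kummer sheaf on $U$, then $H^*(U,\cL)\to H^*(U_\lambda,\cL)$ is $c$-connected.
\end{lemma}

\begin{proof}
We use induction on $c$. For $c=0$, regularity says that $\lambda$ is a point of $U$, and a section of a local system on $U$ is determined by one stalk.

Let $c\ge1$ and let $\mu:\A^{c-1}\to\A^c$ be general. Consider
\[
H^*(U,\cL)\longrightarrow H^*(U_\lambda,\cL)\longrightarrow H^*(U_{\lambda\mu},\cL).
\]
The composite is $(c-1)$-connected by induction, and so is the second map by Fact~\ref{fact:lef}. Hence the first map is $(c-1)$-connected too. It remains to prove surjectivity in degree $c-1$ and injectivity in degree $c$.

Let $b_i=\dim H^i(U_\lambda,\cL)$, and let $b_i^*$ be the corresponding number for a general member of $B_c$. Both vanish for $i>c$. By Fact~\ref{fact:lef} and the previous paragraph, $b_i=b_i^*$ for $i<c-1$, and $b_{c-1}\ge b_{c-1}^*$. By regularity and Fact~\ref{fact:euler}(c), the two alternating sums agree. Therefore
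\begin{equation}\label{eq:betti}
b_c-b_c^*\;=\;b_{c-1}-b_{c-1}^*\;\ge\;0 .
\end{equation}

Take a line $A\subseteq B_c$ through $\lambda$ and a general point. Put $\mathcal U=\{(y,\nu)\in\A^c\times A:\nu(y)\in U\}$, with projection $h:\mathcal U\to A$. Let $\cF=R^ch_!\cL^\vee$. Its stalk at $\nu$ is dual to $H^c(U_\nu,\cL)$, up to a Tate twist. The fibres of $h$ are affine open subsets of $\A^c$, so $R^ih_!\cL^\vee=0$ for $i<c$. The variety $\mathcal U$ is an affine open subset of $\A^{c+1}$. The Leray spectral sequence and Fact~\ref{fact:basic}(c) now give
\[
H^0_c(A,\cF)=H^c_c(\mathcal U,\cL^\vee)=0 .
\]
So $\cF$ has no nonzero section with finite support. This means that its stalk at $\lambda$ injects into its geometric generic stalk, and hence $b_c\le b_c^*$. Both differences in \eqref{eq:betti} are therefore zero. This proves surjectivity in degree $c-1$, and shows that the injection of stalks is a bijection.

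Finally, suppose $\alpha\in H^c(U,\cL)$ restricts to zero on $U_\lambda$. Cup product with the pullback of $\alpha$, followed by the trace, is a morphism $\cF\to R^{2c}h_!\Lambda\to\Lambda(-c)$. It is zero on the stalk at $\lambda$. So it is zero on the generic stalk, and hence at a general $\nu\in A$. By duality, $\alpha$ restricts to zero on $U_\nu$. By Fact~\ref{fact:lef}, $\alpha=0$.
\end{proof}

\section{Hitting-set for two layers of bounded transcendence degree}\label{sec:two}

Fix an $(r,k,\delta)$-circuit over $\overline\F_p$. We may delete zero leaves, zero inner gates and the products that contain them. Put
\[
w=2r+1,\qquad c=2kw=4rk+2k,
\]
and let $\lambda\in B_c$ be regular. Our goal is to show that $\lambda$ preserves $\trdeg\{T_i\}$.

\medskip
\noindent\textbf{Measuring the error - }The map $\lambda:U_\lambda\to U$ is a morphism of smooth varieties. So there is a Gysin morphism
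\[
R\lambda_!\Lambda(c)[2c]\longrightarrow\Lambda(n)[2n]
\]
of complexes on $U$. On the compactly supported cohomology of an open subset, with coefficients in a local system, it induces the dual of restriction. Let $\cD$ be its cone, formed over $\F_q$. For a locally closed $Y\subseteq U$ define
\[
\Err_i(Y):=H_c^{-i}(Y,\cD).
\]
By base change, there is a Frobenius-equivariant exact sequence
\begin{equation}\label{eq:les}
H_c^{2c-i}(Y_\lambda)(c)\longrightarrow H_c^{2n-i}(Y)(n)\longrightarrow\Err_i(Y)\longrightarrow H_c^{2c-i+1}(Y_\lambda)(c).
\end{equation}
The name comes from the trace formula. The alternating sum of the traces of Frobenius on $\Err_*(Y)$ is $\Pr[x\in Y]-\Pr[\lambda(y)\in Y]$, for uniform $x\in\F_q^n$ and $y\in\F_q^c$. From \eqref{eq:les} and Fact~\ref{fact:basic}(a) we get, for every $Y$,
\begin{equation}\label{eq:trivial}
\Err_i(Y)=0\ \text{ for } i<0,\qquad\text{and the weights of }\Err_i(Y)\text{ are at most }1-i .
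\end{equation}
By duality, Lemma~\ref{lem:lef} says that for every Kummer sheaf $\cL$ on $U$,
\begin{equation}\label{eq:char}
H_c^{j}(U,\cD\otimes\cL)=0\quad\text{for all } j\ge-c .
\end{equation}

To pass from characters to gates we use the following form of Fourier inversion. It loses nothing in the dimension of the torus, and this is what lets us bound transcendence degree in place of fanin.

\begin{lemma}[Fourier inversion]\label{lem:mellin}
Let $\cK$ be a complex on $\Gm^M$ and let $b\in\mathbb Z$. Suppose that $H_c^j(\Gm^M,\cK\otimes\cL)=0$ for all $j\ge b$ and all Kummer sheaves $\cL$. Then the cohomology sheaves $\cH^j(\cK)$ vanish for all $j\ge b$.
\end{lemma}
\noindent\emph{Proof: Induction on $M$, see Appendix~\ref{app:two}.}

\medskip
For $J\subseteq[s]$ put
\[
V_J=\{x\in U: f_j(x)\ne0\text{ for all }j\in J\},\qquad Z_J=\{x\in U:f_j(x)=0\text{ for all }j\in J\}.
\]
In particular $V_\emptyset=Z_\emptyset=U$. We write $\Lambda_Y$ for the constant sheaf on $Y$, extended by zero to $U$.

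\begin{lemma}[A few gates]\label{lem:few}
$\Err_i(V_J)=0$ for all $i\le c-2k|J|$.
\end{lemma}

\begin{proof}
Let $\pi:U\to\Gm^M$ be the map whose coordinates are all the products $S_{j,a}$ with $j\in J$. The closure $Y$ of its image has dimension at most $k|J|$. Each $f_j$ with $j\in J$ is a polynomial in these coordinates, so $V_J=\pi^{-1}(O)$ for an open set $O\subseteq Y$.

Put $\cK=R\pi_!\cD$. If $\cL$ is a Kummer sheaf on $\Gm^M$, then $\pi^*\cL$ is a Kummer sheaf on $U$, and $H^j_c(\Gm^M,\cK\otimes\cL)=H^j_c(U,\cD\otimes\pi^*\cL)$. By \eqref{eq:char} and Lemma~\ref{lem:mellin}, $\cH^j(\cK)=0$ for $j\ge-c$. By Fact~\ref{fact:basic}(a), the group $H^j_c(V_J,\cD)=H_c^j(O,\cK)$ then vanishes for $j\ge2k|J|-c$.
\end{proof}

This says nothing when $J$ is large. For the closed sets $Z_J$, however, small sets of gates control all the others.

\begin{lemma}[All gates vanish]\label{lem:and}
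For every $J\subseteq[s]$, we have $\Err_i(Z_J)=0$ for all $i\le w$.
\end{lemma}

\begin{proof}
For $J=\emptyset$ this is Lemma~\ref{lem:few}. Otherwise, the set $W=U\setminus Z_J$ is covered by the open sets $V_{\{j\}}$ with $j\in J$. The sequence
\[
\cdots\to\bigoplus_{I\subseteq J,\,|I|=2}\Lambda_{V_I}\to\bigoplus_{I\subseteq J,\,|I|=1}\Lambda_{V_I}\to\Lambda_W\to0
\]
is exact, since its stalk at a point of $W$ is the augmented chain complex of a simplex. Tensor it with $\cD$. The resulting spectral sequence shows that $\Err_i(W)$ has a filtration by subquotients of the groups $\bigoplus_{|I|=a+1}\Err_{i-a}(V_I)$, for $a\ge0$.

Let $i\le w-1$. The terms with $a>i$ vanish by \eqref{eq:trivial}. For $a\le i$ we have
\[
i-a\;\le\;w-1-a\;\le\;2k(w-1-a)\;=\;c-2k(a+1),
\]
so these terms vanish by Lemma~\ref{lem:few}. Thus $\Err_i(W)=0$ for $i\le w-1$. The exact sequence $\Err_i(U)\to\Err_i(Z_J)\to\Err_{i-1}(W)$ finishes the proof.
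\end{proof}

We now come to $V:=V_{[s]}$, the set on which the symbol of the $T_i$'s lives. Its resolution by closed sets runs in the opposite direction, so sets $J$ of every size contribute to every degree. This is where we use weights.

\begin{lemma}[No gate vanishes]\label{lem:or}
For every $i$, all weights of the kernel of $H^i(V)\to H^i(V_\lambda)$ are at least $w$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:and}, the group $\Err_i(Z_J)$ can be nonzero only for $i\ge w+1$. So by \eqref{eq:trivial} its weights are at most $-w$, for \emph{all} $i$ and $J$. The sequence
\[
0\to\Lambda_V\to\Lambda_U\to\bigoplus_{|J|=1}\Lambda_{Z_J}\to\bigoplus_{|J|=2}\Lambda_{Z_J}\to\cdots
\]
is exact, as one checks on stalks. Hence $\Err_i(V)$ has a Frobenius-stable filtration by subquotients of the groups $\bigoplus_{|J|=a}\Err_{i+a}(Z_J)$, for $a\ge0$. Its weights are therefore at most $-w$.

By \eqref{eq:les}, the same bound holds for the cokernel of $H_c^{2c-i}(V_\lambda)(c)\to H_c^{2n-i}(V)(n)$. The kernel in the statement is the dual of this cokernel.
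\end{proof}

\begin{theorem}[Regular is faithful]\label{thm:faithful}
Over $\overline\F_p$, let $F\ne0$ be the output of an $(r,k,\delta)$-circuit. If $\lambda:\A^{4rk+2k}\to\A^n$ is regular for its leaves, then $F\circ\lambda\ne0$.
\end{theorem}

\begin{proof}
Let $T_1,\ldots,T_\rho$ be a transcendence basis of the $T_i$'s, so that $0\le\rho\le r$. These polynomials have no zeros on $V$. By Lemma~\ref{lem:symbol}, their symbol in $H^\rho(V)$ is nonzero; for $\rho=0$ it is the class $1$. It is a Frobenius eigenvector of weight $2\rho<w$. By Lemma~\ref{lem:or}, its restriction to $V_\lambda$ is nonzero. In particular, $V_\lambda$ is nonempty.

This restriction is the symbol of $T_1\circ\lambda,\ldots,T_\rho\circ\lambda$. So these polynomials are algebraically independent by Lemma~\ref{lem:symbol}, and Lemma~\ref{lem:faithful} applies.
\end{proof}

The bound $\delta$ was not used in this theorem. It is needed only to find a regular map efficiently.

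\begin{lemma}[Every field]\label{lem:transfer}
Over any field $\K$, let $F\ne0$ be the output of an $(r,k,\delta)$-circuit. If $\lambda:\A^{4rk+2k}\to\A^n$ passes the tests for its leaves, then $F\circ\lambda\neq0$.
\end{lemma}
\noindent\emph{Proof: Specialize to a finite field, see Appendix~\ref{app:two}.}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An affine map $\A^c\to\A^n$ has $M=n(c+1)$ entries. Number them by $u\in[M]$. With $E=E(c,\delta)\ge1$ as in Section~\ref{sec:leaves}, put
\[
Q=EM^E+1,\qquad a_u=\sum_{e=0}^{E}u^eQ^e .
\]
Let $\lambda$ be the map over $\K=\F(t)$ whose $u$-th entry is $t^{a_u}$.

A monomial of degree at most $E$ in the entries corresponds to a multiset of at most $E$ elements of $[M]$. At $\lambda$ it becomes a power of $t$. The base-$Q$ digits of the exponent are the size and the first $E$ power sums of the multiset. By Newton's identities, these determine the multiset. So no nonzero polynomial over $\F$ of degree at most $E$ vanishes at $\lambda$. In particular, $\lambda$ passes the tests for every set of leaves over $\F$.

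By Lemma~\ref{lem:transfer}, $F\circ\lambda$ is a nonzero element of $\F[t,y_1,\ldots,y_c]$ whenever $F\ne0$. Its degree is at most $d$ in each $y_j$, and at most $dQ^{E+1}$ in $t$. So it is nonzero somewhere on a grid with $(d+1)^c(dQ^{E+1}+1)$ points. The image of this grid is the hitting-set. Since $Q^{E+1}=n^{O_{r,k,\delta}(1)}$, it can be written down in the stated time.
\end{proof}

\subsection{Restriction to linear leaves}

We use the following form of a lemma of Gabizon and Raz \cite{GR08}. Put $v_j=(t^{j},t^{2j},\ldots,t^{nj})$.

\begin{lemma}[Vandermonde map]\label{lem:gr}
Let $h_1,\ldots,h_e$ be linearly independent homogeneous linear forms over $\F$, and let $j_1<\cdots<j_e$ be positive integers. Then $\det\big(h_a(v_{j_b})\big)_{a,b}\ne0$.
\end{lemma}
\noindent\emph{Proof: Cauchy--Binet, see Appendix~\ref{app:two}.}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Work over $\K=\F(t,z)$, and put $\lambda(y)=zv_1+\sum_{j=1}^cy_jv_{j+1}$. Up to the names of the variables, this is the map in the statement. For a leaf $g$, let $\bar g$ be its homogeneous part of degree one. The coefficient vector of $g\circ\lambda$ is
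\[
\big(g(0)+z\,\bar g(v_1),\ \bar g(v_2),\ \ldots,\ \bar g(v_{c+1})\big).
\]
A test is a minor formed from the rows of some leaves $g_1,\ldots,g_e$, with $e\le c+1$. Suppose that it is not identically zero.
\begin{enumerate}
\item If the minor omits the first column, then the $\bar g_a$'s must be linearly independent. So it is nonzero at $\lambda$ by Lemma~\ref{lem:gr}.
\item If the minor uses the first column, then the $g_a$'s must be linearly independent. When the $\bar g_a$'s are independent too, the coefficient of $z$ is nonzero by Lemma~\ref{lem:gr}. Otherwise, row operations over $\F$ turn one $g_a$ into the constant $1$ and leave the others with independent homogeneous parts. Expanding along that row reduces to the first case.
\end{enumerate}
So $\lambda$ passes the tests, and $F\circ\lambda\ne0$ by Lemma~\ref{lem:transfer}. A grid for $(t,z,y)$ with $((c+1)nd+1)(d+1)^{c+1}$ points gives the hitting-set.
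\end{proof}

\section{Lower bound for the determinant}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume that $\F$ is algebraically closed. Suppose that $c+1=4rk+2k+1\le n-1$. For a nonzero $v\in\F^n$, let $H_v$ be the space of $n\times n$ matrices $X$ with $Xv=0$. The homogeneous linear forms that vanish on $H_v$ are the forms $u^{\top}Xv$. A nonzero such form determines the point $[v]\in\mathbb P^{n-1}$.

Let $W$ be the span of the homogeneous parts of at most $c+1$ leaves. The points $[v]$ for which restriction to $H_v$ is not injective on $W$ form the image of a subvariety of $\mathbb P(W)$. This image has dimension at most $n-2$. There are finitely many $W$, so we can choose $v$ outside all these images. Then restriction to $H_v$ preserves linear independence for any $c+1$ or fewer leaves, and also for their homogeneous parts.

Choose linear coordinates on $H_v$, and let $\lambda$ be the map into $H_v$ given by the formula in the proof of Theorem~\ref{thm:linear}. That proof used only the two independence properties just mentioned, so $\lambda$ passes the tests for the original leaves. By Lemma~\ref{lem:transfer}, $\det\circ\lambda\ne0$. But every matrix in $H_v$ is singular, which is a contradiction.
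\end{proof}

\section{Conclusion}

Figure~\ref{fig} compares our hitting-sets with earlier ones. We end with three problems.

The first is to add further layers. Lemma~\ref{lem:or} concerns constant coefficients. A version for all Kummer sheaves on $V$, including those ramified along every inner gate, would let the argument repeat to any constant depth. Such sheaves do not extend to $U$ as local systems, so our inclusion-exclusion does not reach them.

The second is depth $4$ with constant top fanin and arbitrary sparse factors. By Theorem~\ref{thm:faithful}, a regular map would suffice, but we cannot construct one when the leaves have large degree.

The third is to bound $E(c,\delta)$ explicitly for $\delta\ge2$. This would make the exponent of $n$ in Theorem~\ref{thm:main} explicit, as the exponent of $d$ already is.

\begin{figure}[h]
\caption{Comparison with earlier polynomial time hitting-sets}\label{fig}
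\centering\small
\begin{tabular}{|l|l|l|}
\hline
Model & Characteristic & Reference\\\hline
$\Sigma^k\Pi\Sigma$ & any & \cite{SS12}\\
one layer of bounded $\trdeg$, linear leaves & zero or large & \cite{ASSS}\\
$\Sigma^3\Pi\Sigma\Pi^\delta$ & zero & \cite{GOS25}\\
$\Sigma^k\Pi\Sigma\Pi^2$ & zero & \cite{GOSSS26}\\\hline
two layers of bounded $\trdeg$, linear leaves & any & Theorem~\ref{thm:linear}\\
two layers of bounded $\trdeg$, leaves of degree $\delta$ & any & Theorem~\ref{thm:main}\\\hline
\end{tabular}
\end{figure}

\appendix
\section{Missing Proofs}

\subsection{Preliminaries: Cohomology and faithful maps}\label{app:prel}

\begin{proof}[Proof of Lemma~\ref{lem:symbol}]
Let $\tau=(T_1,\ldots,T_\rho):V\to\Gm^\rho$. If the $T_i$'s are dependent, then $\tau$ factors through a closed subvariety of dimension less than $\rho$. This subvariety is affine, so its $H^\rho$ vanishes by Fact~\ref{fact:basic}(c). Hence $\tau^*\theta_\rho=0$.

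For the converse, we first show that $\theta_\rho$ is nonzero on every dense open $O\subseteq\Gm^\rho$. This is clear for $\rho=0$. For $\rho\ge1$, let $O'$ be the complement in $\A^1\times\Gm^{\rho-1}$ of the closure of $\Gm^\rho\setminus O$. Then $O'\setminus O$ is a dense open subset $O''$ of $\{0\}\times\Gm^{\rho-1}$. The residue map $H^\rho(O)\to H^{\rho-1}(O'')(-1)$ of the Gysin sequence sends $\theta_\rho$ to a nonzero multiple of $\theta_{\rho-1}$. Indeed, it does so when $O=\Gm^\rho$, and it commutes with restriction to open sets. The claim follows by induction.

Now suppose that the $T_i$'s are independent, so that $\tau$ is dominant. Take the closure of a closed point of the generic fibre, and shrink the base. This gives a subvariety $V'\subseteq V$ that is finite and flat, of some degree $e\ge1$, over a dense open $O\subseteq\Gm^\rho$. Pullback to $V'$ followed by the trace is multiplication by $e$ on $H^\rho(O)$, whether or not $V'\to O$ is separable. Since $\Lambda$ has characteristic zero, $\tau^*\theta_\rho$ is nonzero on $V'$. So it is nonzero on $V$.
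\end{proof}

\subsection{Preserving the leaves}\label{app:tests}

\begin{proof}[Proof of Lemma~\ref{lem:tests}]
Fix $e\le c$. Let $\Omega\subseteq B_e$ be the dense open set where all the tests that are not identically zero are nonzero. It contains the restriction of $\lambda$ to the first $e$ coordinates. So it suffices to show that $\chi(U_\nu)$ is constant for $\nu\in\Omega$.

For $S\subseteq\cP$, let $X_S(\nu)\subseteq\A^e$ be the common zero set of the polynomials $g\circ\nu$ with $g\in S$. By additivity,
\[
\chi(U_\nu)=\sum_{S\subseteq\cP}(-1)^{|S|}\chi(X_S(\nu)).
\]
We show that each term is constant on $\Omega$. This is clear for $S=\emptyset$. Otherwise, choose a maximal $S'\subseteq S$ whose members stay linearly independent after composition with the generic point of $B_e$. Then $1\le|S'|\le N$.

Let $\nu\in\Omega$. Since the minors are among the tests, the polynomials $g\circ\nu$ with $g\in S'$ are linearly independent. They span all $g\circ\nu$ with $g\in S$, because the rank at $\nu$ cannot exceed the generic rank. Hence $X_S(\nu)=X_{S'}(\nu)$. Pad $S'$ to an $N$-tuple by repeating an element. The same members of $\Theta_{e,\delta}$ vanish on this tuple for all $\nu\in\Omega$, and they determine $\chi(X_{S'}(\nu))$.
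\end{proof}

\subsection{Hitting-set for two layers of bounded transcendence degree}\label{app:two}

\begin{proof}[Proof of Lemma~\ref{lem:mellin}]
The case $M=0$ is trivial. Let $M=1$. Suppose that the top nonzero cohomology sheaf is $\cF=\cH^e(\cK)$, with $e\ge b$. Consider the spectral sequence
\[
E_2^{i,j}=H^i_c(\Gm,\cH^j(\cK)\otimes\cL)\ \Longrightarrow\ H_c^{i+j}(\Gm,\cK\otimes\cL).
\]
Only $i=0,1,2$ occur, so the only differentials are $E_2^{0,j}\to E_2^{2,j-1}$. The terms $E_2^{1,e}$ and $E_2^{2,e}$ survive. Hence they vanish for every Kummer sheaf $\cL$.

The group $E_2^{2,e-1}$ is the space of coinvariants of the generic stalk of $\cH^{e-1}(\cK)\otimes\cL$ under monodromy. So it vanishes for all but finitely many $\cL$. There are infinitely many Kummer sheaves, so for some $\cL$ the term $E_2^{0,e}$ survives too, and is zero. This term is the space of finitely supported sections of $\cF\otimes\cL$, whose dimension does not depend on $\cL$.

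Thus $H_c^*(\Gm,\cF\otimes\cL)=0$ for every $\cL$. By Fact~\ref{fact:gm}, $\cF$ has a Kummer quotient $\cL_0$. But then $H^2_c(\Gm,\cF\otimes\cL_0^\vee)\ne0$, which is a contradiction.

For $M>1$, let $\pi:\Gm^M\to\Gm^{M-1}$ forget the last coordinate. Let $\cL'$ be a Kummer sheaf pulled back from that coordinate. By the projection formula, $R\pi_!(\cK\otimes\cL')$ satisfies the hypothesis on $\Gm^{M-1}$. By induction, its cohomology sheaves vanish in degrees at least $b$. This holds for every $\cL'$. So, by base change, the restriction of $\cK$ to each closed fibre of $\pi$ satisfies the hypothesis with $M=1$. Hence $\cH^j(\cK)$ has zero stalk at every closed point for $j\ge b$, and therefore vanishes.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:transfer}]
Suppose that $F\circ\lambda=0$. Fix a nonzero annihilating polynomial for every $k+1$ of the products feeding any one inner gate, and for every $r+1$ of the $T_i$'s. Let $R\subseteq\K$ be the ring generated by the following finitely many elements:
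\begin{itemize}
\item the coefficients of the leaves, of $C,C_1,\ldots,C_s$, of $\lambda$ and of the annihilating polynomials;
\item the inverse of one nonzero coefficient of $F$, and of one nonzero coefficient of each annihilating polynomial;
\item the inverses of the nonzero values that the tests take at the restrictions of $\lambda$.
\end{itemize}
The quotient of $R$ by a maximal ideal is a finite field. Over this field we obtain an $(r,k,\delta)$-circuit, because the annihilating polynomials remain nonzero. Its output is nonzero and is killed by the reduction of $\lambda$.

A test that was identically zero remains so, and every other test keeps a nonzero value. So the reduced map passes the tests. It still does after any zero leaves are deleted. This contradicts Lemma~\ref{lem:tests} and Theorem~\ref{thm:faithful}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gr}]
Let $A$ be the $e\times n$ coefficient matrix of the forms. By Cauchy--Binet, the determinant equals $\sum_I\det(A_I)\det(t^{i_aj_b})_{a,b}$, where $I=\{i_1<\cdots<i_e\}$ ranges over the column bases of $A$. By the rearrangement inequality, the second factor has degree exactly $\sum_ai_aj_a$. The basis chosen greedily from the largest index downwards dominates every other basis term by term. Since all $j_a$ are positive, this basis alone attains the largest degree. So the sum is nonzero.
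\end{proof}

\end{document}
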